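\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\cM}{\mathcal{M}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Recognizing Murasugi sums and stabilizations of open books}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Murasugi sum combines two open books into one, and a stabilization is a plumbing with a Hopf band. We give an algorithm that decides whether an open book is a stabilization, and whether it is a nontrivial Murasugi sum. There is no restriction on the page, the monodromy, or the ambient 3-manifold. In particular, one can decide whether the fiber surface of a link in $S^3$ is a Murasugi sum, and whether a Hopf band can be deplumbed from it. Both properties are witnessed by arcs on the page. We show that long witnesses can be shortened, and we find a bound on a shortest witness by a search in Presburger arithmetic.
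\end{abstract}

\maketitle

\section{Introduction}

An open book presents a closed 3-manifold by means of a surface, the \emph{page}, and a homeomorphism of that surface, the \emph{monodromy}. Open books of the 3-sphere correspond to fibered links. The basic way to build them is the \emph{Murasugi sum}, which glues two pages along a polygon and composes the monodromies~\cite{Stallings, Gabai1, Gabai2}; see~\cite{Kindred} for a recent survey. Plumbing on a Hopf band is the special case known as \emph{stabilization}. This is the move that relates open books supporting the same contact structure~\cite{Giroux}, and together with its inverse it generates all fibered links in $S^3$~\cite{GirouxGoodman}. In this paper we consider the reverse problem: given an open book, decide whether it arises from one of these operations.

There are many results for particular families. Melvin and Morton found fibered knots of genus two that are not plumbings of Hopf bands~\cite{MelvinMorton}, and Baader and Misev showed that the number of stabilizations needed to reach such a plumbing is unbounded~\cite{BaaderMisev}. Lekili constructed right-veering open books of overtwisted contact structures that do not destabilize~\cite{Lekili}. Saito and Yamamoto obtained an obstruction to being a Murasugi sum from the arc complex~\cite{SaitoYamamoto}. Etnyre and Li characterized destabilization in terms of an arc complex, and used this to find planar open books of the tight 3-sphere that do not destabilize~\cite{EtnyreLi}. These arguments do not give a procedure that applies to every open book. To our knowledge, neither property was known to be decidable, even for pseudo-Anosov monodromies.

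Algorithms do exist for some neighboring questions. One can decide whether a closed braid destabilizes, by work of Malyutin~\cite{Malyutin} and of LaFountain and Menasco~\cite{LaFountainMenasco}. Kegel and Ren recently showed that strong quasipositivity of links is decidable~\cite{KegelRen}. The conjugacy problem for mapping classes is solvable, with a linear bound on the conjugator due to Tao~\cite{Tao}. In our situation, however, the summands are unknown, so there is no second mapping class to compare with. A search through the arcs on the page will find a decomposition if there is one. The difficulty is to know when to stop, since the relevant arcs can be twisted without bound by maps that are not symmetries of the open book; see Example~\ref{Ex:Twist}.

The first main result of this paper is Theorem~\ref{Thm:Main}, which gives an algorithm for both problems, for all open books. For links in $S^3$, it decides whether a fiber surface is a nontrivial Murasugi sum, and whether a Hopf band of a given sign can be deplumbed from it.

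The second main result is Theorem~\ref{Thm:Chains}, from which the first follows. It concerns sequences of arc and curve systems in which consecutive terms are disjoint, and which are periodic under the monodromy. We show that every such sequence can be replaced by a short one in which consecutive terms have the same relative position, and that the bound is computable. The replacement is modeled on the shortening argument of Rips and Sela~\cite{RipsSela}, applied to geodesic laminations. Arguments of that kind use compactness and give no bound. We recover one by weakening disjointness to a condition that can be expressed in Presburger arithmetic.

Our algorithm removes one summand at a time, and we do not estimate its running time. It does not decide whether a fiber surface can be reduced all the way to a disk by removing Hopf bands; see Remark~\ref{Rem:Limits}.

\subsection{Organization}
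Section~\ref{Sec:Prelim} contains definitions and the statements of the two theorems. In Section~\ref{Sec:Normal} we use normal coordinates to reduce Theorem~\ref{Thm:Chains} to a statement with no algorithmic content. That statement is proved in Section~\ref{Sec:Shortening}. Applications, including the proof of Theorem~\ref{Thm:Main}, are in Section~\ref{Sec:Applications}.

\section{Preliminaries and main results}\label{Sec:Prelim}

Throughout, $S$ is a compact, connected, oriented surface with nonempty boundary, other than a disk. We write $\Mod(S)$ for the group of homeomorphisms fixing $\partial S$ pointwise, up to isotopy rel boundary, and $T_c$ for the right-handed Dehn twist about a curve $c$. An \emph{open book} is a pair $(S,\phi)$ with $\phi\in\Mod(S)$. As input to an algorithm, $\phi$ is a word in a fixed finite generating set of Dehn twists.

\begin{definition}\label{Def:Sum}
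The open book $(S,\phi)$ is a \emph{Murasugi sum} of $(S_1,\phi_1)$ and $(S_2,\phi_2)$ if the following hold.
\begin{enumerate}
\item $S=S_1\cup S_2$, and $P=S_1\cap S_2$ is a polygon. The sides of $P$ alternate between arcs of $\partial S_1$ properly embedded in $S_2$ and arcs of $\partial S_2$ properly embedded in $S_1$.
\item $\phi=\phi_1\phi_2$, where each $\phi_i$ is extended by the identity.
\end{enumerate}
The sum is \emph{nontrivial} if neither $S_i$ is a disk.
\end{definition}

\begin{definition}\label{Def:Stab}
The open book $(S,\phi)$ is a \emph{positive stabilization} if $S$ is obtained from a connected surface $S'$ by attaching a 1-handle, and $\phi=T_c\,\phi'$, where $\phi'\in\Mod(S')$ and the simple closed curve $c$ runs over the handle once. A \emph{negative stabilization} is defined using $T_c^{-1}$.
\end{definition}

\begin{theorem}\label{Thm:Main}
There is an algorithm that takes an open book $(S,\phi)$ and decides each of the following:
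\begin{enumerate}
\item whether it is a positive stabilization, and whether it is a negative stabilization;
\item whether it is a nontrivial Murasugi sum.
\end{enumerate}
When the answer is yes, the algorithm produces such a decomposition.
\end{theorem}

We now set up the statement behind Theorem~\ref{Thm:Main}. Fix a set $V$ consisting of one point on each component of $\partial S$. A \emph{system} is a compact, properly embedded 1-manifold in $S-V$ with no null-homotopic closed component and no arc parallel into $\partial S$. Systems are taken up to isotopy, during which endpoints may slide along $\partial S$ but may not cross $V$. Two systems are \emph{disjoint} if they have disjoint representatives. Each component of $\partial S-V$ is an interval, so the following holds.

\begin{remark}\label{Rem:Endpoints}
If two representatives of a system have the same endpoints, then they are isotopic rel endpoints.
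\end{remark}

Fix a triangulation $\Delta$ of $S$ with vertex set $V$. The components of $\partial S-V$ are among its edges. The \emph{weight} $|\sigma|$ of a system $\sigma$ is the least number of points in which a representative meets the edges of $\Delta$.

\begin{definition}\label{Def:Chain}
Fix $\phi\in\Mod(S)$ and $k\geq 1$. A sequence of systems $(\sigma_j)_{j\in\ZZ}$ has \emph{period $k$} if $\sigma_{j+k}=\phi(\sigma_j)$ for all $j$. It is a \emph{chain} if in addition $\sigma_j$ and $\sigma_{j+1}$ are disjoint for all $j$.

A \emph{move} on a sequence of period $k$ is a sequence $(Z_j)_{j\in\ZZ}$ in $\Mod(S)$ such that, for all $j$,
\[ Z_{j+k}=\phi Z_j\phi^{-1} \quad\text{and}\quad Z_j(\sigma_{j+1})=Z_{j+1}(\sigma_{j+1}). \]
The \emph{result} of the move is the sequence $\sigma_j'=Z_j(\sigma_j)$.
\end{definition}

The result again has period $k$. Moreover, $Z_j$ carries the pair $(\sigma_j,\sigma_{j+1})$ to the pair $(\sigma'_j,\sigma'_{j+1})$, so a move takes a chain to a chain. Moves can be composed and inverted term by term. We call two chains \emph{equivalent} if they differ by a move.

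\begin{example}\label{Ex:Twist}
Let $a$ be an arc disjoint from $\phi(a)$, so that $(\phi^j(a))$ is a chain of period one. Suppose that $y$ is a closed curve disjoint from $\phi(y)$, and that $a$ crosses $y$ but misses $\phi(y)$ and $\phi^{-1}(y)$. Put $Z_0=(T_yT_{\phi(y)})^n$. Then
\[ Z_0(a)=T_y^n(a), \qquad Z_0(\phi(a))=T_{\phi(y)}^n(\phi(a))=\phi(Z_0(a)). \]
Thus $Z_0$ determines a move. Each of the infinitely many arcs $T_y^n(a)$ lies in the same position relative to its image as $a$ does, although $Z_0$ need not commute with $\phi$.
\end{example}

\begin{theorem}\label{Thm:Chains}
There is an algorithm that takes $S$, $\phi$ and $k$ and computes a number $R$ with the following property. Every chain of period $k$ is equivalent to a chain $(\sigma_j)$ in which each component of $\sigma_0,\dots,\sigma_{k-1}$ has weight at most $R$.
\end{theorem}

\section{Normal coordinates and arithmetic}\label{Sec:Normal}

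A system $\sigma$ has a normal representative with respect to $\Delta$. It is determined by its \emph{coordinates} $x_e$, the numbers of points in which this representative meets the edges $e$, and $|\sigma|=\sum_e x_e$. A \emph{normal path} of length $n$ is a concatenation of $n$ normal arcs in consecutive triangles, up to normal isotopy. We say $\sigma$ \emph{contains} a normal path if the path occurs along one of its components. It may wrap several times around a closed component.

Presburger arithmetic is the first-order theory of the integers with addition and order. We use the following theorem~\cite{Presburger}.

\begin{theorem}[Presburger]\label{Thm:Presburger}
There is an algorithm that decides whether a sentence of Presburger arithmetic is true. \qed
\end{theorem}

\begin{lemma}\label{Lem:Definable}
One can compute Presburger formulas in the coordinates that define each of the following:
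\begin{enumerate}
\item the set of all systems;
\item the relation $\sigma'=f(\sigma)$, for a given $f\in\Mod(S)$;
\item the set of systems containing a given normal path;
\item the set of systems with a component of weight greater than a given number $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
A vector of nonnegative integers describes a normal 1-manifold if and only if it satisfies the triangle inequalities and the parity condition in every triangle. This 1-manifold is a system unless some component is the link of a vertex. That happens exactly when every corner at that vertex contains a normal arc. This gives (1).

Any two triangulations with vertex set $V$ are related by flips~\cite{Hatcher}, so a search finds a sequence of flips from $\Delta$ to $f^{-1}(\Delta)$. Flipping the diagonal $e$ of a quadrilateral with sides $a,b,c,d$, in cyclic order, replaces $x_e$ by $\max(x_a+x_c,\,x_b+x_d)-x_e$. This gives (2).

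Number the points on each edge $e$ from $1$ to $x_e$. The condition that two numbered points are joined by a normal arc at a given corner is a linear equation together with linear inequalities. For (3), we ask for a sequence of points joined in turn at the prescribed corners. For (4), we ask for $R+1$ distinct points joined in turn.
\end{proof}

We have no such formula for disjointness, so we test it only at a bounded scale. Two normal paths \emph{cross} if they have lifts to the universal cover with the following property. The lifts run together through one or more consecutive edges, both continue past each end of this common part, and the first arrives from one side of the second and leaves on the other side. Disjoint systems do not contain a pair of crossing paths.

\begin{definition}\label{Def:Admissible}
A sequence $(\sigma_j)$ of period $k$ is \emph{$R$-admissible} if:
\begin{enumerate}
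\item for $0\leq j<k$, no normal path of length at most $R$ in $\sigma_j$ crosses a normal path of length at most $R$ in $\sigma_{j+1}$;
\item some component of one of $\sigma_0,\dots,\sigma_{k-1}$ has weight greater than $R$.
\end{enumerate}
\end{definition}

Consider the following statement.
\begin{itemize}
\item[$(*_R)$] Every $R$-admissible sequence of period $k$ admits a move $(Z_j)$ such that $Z_0,\dots,Z_{k-1}$ have word length at most $R$, and
\[ \sum_{j=0}^{k-1}|Z_j(\sigma_j)|<\sum_{j=0}^{k-1}|\sigma_j|. \]
\end{itemize}

\begin{proposition}\label{Prop:SomeR}
For every $S$, $\phi$ and $k$, there exists $R$ such that $(*_R)$ holds.
\end{proposition}

The proof occupies the next section.

\begin{proof}[Proof of Theorem~\ref{Thm:Chains}]
A sequence of period $k$ is determined by the coordinates of $\sigma_0,\dots,\sigma_{k-1}$. By periodicity, the equations defining a move need only be checked for $0\leq j<k$. There are finitely many normal paths of length at most $R$, and finitely many words of length at most $R$. Hence by Lemma~\ref{Lem:Definable}, we can write $(*_R)$ as a sentence of Presburger arithmetic. Use Theorem~\ref{Thm:Presburger} to test $(*_R)$ for $R=1,2,\dots$, and stop at the first $R$ for which it holds. The search stops by Proposition~\ref{Prop:SomeR}.

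Given an equivalence class of chains, choose a member minimizing $\sum_{j=0}^{k-1}|\sigma_j|$. Being a chain, it satisfies condition (1) of Definition~\ref{Def:Admissible}. By minimality and $(*_R)$, it cannot satisfy condition (2).
\end{proof}

\section{Limits and shortening}\label{Sec:Shortening}

Make each triangle of $\Delta$ an ideal hyperbolic triangle. This gives $X=S-V$ a hyperbolic metric in which the edges of $\Delta$ are geodesics. The double of $X$ along $\partial X$ is a complete hyperbolic surface of finite area, and a system doubles to a union of essential, nonperipheral curves. Thus each component of a system is represented by a closed geodesic or by a geodesic segment orthogonal to $\partial X$. We use these representatives from now on, counting parallel components with multiplicity. They minimize the number of intersections with $\Delta$ in their homotopy classes.

By a \emph{lamination} we mean the part in $X$ of a compact geodesic lamination of the double that is invariant under the reflection. Its leaves meet $\partial X$ orthogonally. Two leaves intersect transversely if and only if they contain a pair of crossing normal paths. A minimal lamination is \emph{interior} if it misses $\partial X$. It is then either a closed geodesic or \emph{irrational}, with uncountably many leaves, each dense in it.

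We use the following standard facts; see~\cite{CassonBleiler, CEG}, and~\cite{Buser} for collars.

\begin{enumerate}
\item[(L1)] All laminations lie in one compact set $K\subset X$, the complement of horoball neighborhoods of the points of $V$. The space of laminations is compact in the Hausdorff topology. The group $\Mod(S)$ acts on it continuously, and preserves transverse intersection.
\item[(L2)] In the double, a lamination consists of finitely many minimal sublaminations, together with finitely many other leaves whose ends are asymptotic to these.
\item[(L3)] A simple closed geodesic $c$ has a collar with the following property. If a component of a system enters the collar and is not $c$ itself, then it runs across the collar from one side to the other.
\item[(L4)] An irrational interior lamination $\lambda$ lies in a smallest convex subsurface, which is contained in $K$. Let $Y(\lambda)$ be this subsurface with thin collars of its boundary removed. Then $\lambda$ \emph{fills} $Y(\lambda)$: it meets every essential arc and every essential nonperipheral curve in $Y(\lambda)$.
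\end{enumerate}

When $\lambda$ is a closed geodesic, let $Y(\lambda)$ be an annular neighborhood of it. In either case, a system that does not cross $\lambda$ is fixed by every mapping class supported in $Y(\lambda)$. If $\lambda$ and $\lambda'$ are disjoint, then $Y(\lambda)$ and $Y(\lambda')$ can be taken disjoint, so mapping classes supported in them commute.

\subsection{Closed leaves}

\begin{lemma}\label{Lem:Closed}
Let $\sigma^n$ be systems converging to a lamination $\Lambda$. Let $c_1,\dots,c_s$, with $s\geq1$, be distinct interior closed leaves of $\Lambda$ that are not components of any $\sigma^n$. Then $\Lambda$ has leaves spiraling onto each $c_i$ from both sides, all with the same handedness. Set $e_i=1$ if this is the handedness of $T_{c_i}$, and $e_i=-1$ otherwise. Then for all large $n$,
\[ |T_{c_1}^{-e_1}\cdots T_{c_s}^{-e_s}(\sigma^n)|<|\sigma^n|. \]
\end{lemma}

\begin{proof}
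Consider $c=c_i$. For large $n$, the system $\sigma^n$ enters the collar of $c$, and by (L3) each of its strands there runs across. No leaf of $\Lambda$ is transverse to $c$, so the angles at which these strands meet $c$ tend to zero. Hence they wind around the collar more and more times. For each $n$ they wind in the same direction, because they are disjoint. In the limit they give leaves spiraling onto $c$ from both sides. Spirals of opposite handedness on one side of $c$ would cross. So the direction is the same for all large $n$, and it is the handedness of all the spirals.

Choose a short arc $J$ transverse to $c$, inside the collar and inside one triangle. For large $n$, every strand meets $J$ at least twice. In each strand, replace one full turn between consecutive points of $J$ by a subarc of $J$. The turn meets $\Delta$ and the subarc does not, so the number of intersections with $\Delta$ drops. Up to homotopy, this is the effect of $T_c^{-e_i}$. We may do this in all $s$ collars at once, since they can be taken disjoint.
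\end{proof}

\subsection{Irrational laminations}

Let $\lambda$ be irrational and interior, and let $g$ be a diffeomorphism of $Y(\lambda)$. For a geodesic segment $\ell$ in $Y(\lambda)$, write $|\ell|$ for its length, and $\|g(\ell)\|$ for the length of the geodesic homotopic to $g(\ell)$ rel endpoints. Define $\kappa(g,\lambda)$ to be the infimum of the numbers $\epsilon$ for which there is a constant $C$ with
\[ \|g(\ell)\|\leq \epsilon\,|\ell|+C \quad\text{for all segments $\ell$ of leaves of $\lambda$.} \]
This depends only on the isotopy class of $g$, even if the isotopy moves $\partial Y(\lambda)$. Homeomorphisms of compact surfaces lift to quasi-isometries. So changing the hyperbolic metric on $Y(\lambda)$ changes $\kappa$ by a bounded factor. Likewise, for $f\in\Mod(S)$ there is a constant $C_f$, independent of $g$, such that
\begin{equation}\label{Eq:Conjugate}
\kappa(fgf^{-1},f(\lambda))\leq C_f\,\kappa(g,\lambda).
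\end{equation}

\begin{lemma}\label{Lem:Contract}
Let $\lambda$ be irrational and interior, and let $f\in\Mod(S)$ satisfy $f(\lambda)=\lambda$. For every $\epsilon>0$ there exists $g\in\Mod(S)$, supported in $Y(\lambda)$ and commuting with $f$, such that $\kappa(g,\lambda)<\epsilon$.
\end{lemma}

\begin{proof}
Write $Y=Y(\lambda)$. We may assume $f(Y)=Y$. Let $\bar f$ be the isotopy class of $f|_Y$, where isotopies may move $\partial Y$. It preserves a minimal filling lamination. By the Nielsen--Thurston classification~\cite{CassonBleiler, FarbMargalit}, either $\bar f$ has finite order, or it is pseudo-Anosov and $\lambda$ is its stable or unstable lamination. We first find a class $\bar g$ that commutes with $\bar f$, preserves each component of $\partial Y$, and satisfies $\kappa(\bar g,\lambda)<\epsilon$.

\smallskip
\textbf{Case I:} $\bar f$ is pseudo-Anosov. One of $\bar f^{\pm1}$ expands the leaves of $\lambda$ at a uniform exponential rate, so the powers of its inverse contract them. Take $\bar g=\bar f^{\pm N}$, where $N$ is large and $\bar f^N$ preserves each boundary component.

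\smallskip
\textbf{Case II:} $\bar f$ has finite order $N$. Give $Y$ a hyperbolic metric with geodesic boundary in which $\bar f$ is represented by an isometry $\rho$. A nontrivial power of $\rho$ that preserves a leaf of $\lambda$ fixes a point on it, so only finitely many leaves are preserved in this way. Choose $p$ on some other leaf. Then the points $\rho^i(p)$, for $0\leq i<N$, lie on distinct leaves.

For small $\delta$, let $B_\delta$ be the union of the disks of radius $\delta$ about these points. It cuts the leaves of $\lambda$ into segments, which we call \emph{returns}. Their lengths are bounded above, by minimality. The infimum $m_\delta$ of their lengths tends to infinity as $\delta\to0$. Otherwise, in the limit, we would find a closed leaf or a leaf through two of the points $\rho^i(p)$.

The returns are disjoint essential arcs in $Y-B_\delta$, so the number of their isotopy classes is bounded independently of $\delta$. One return from each class, together with the disks of $B_\delta$ as vertices, forms a ribbon graph $\Gamma_\delta\subset Y$. Since $\lambda$ is minimal and fills $Y$, this graph is connected, and its complementary regions are disks and collars of components of $\partial Y$. The map $\rho$ induces an automorphism of $\Gamma_\delta$.

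There are finitely many isomorphism types of such ribbon graphs, equipped with an automorphism and with a labeling of the collar regions by components of $\partial Y$. Choose $\delta_1,\delta_2,\ldots\to0$ all of the same type. We obtain orientation-preserving diffeomorphisms $h_r$ of $Y$, preserving each boundary component, such that $h_r(\Gamma_{\delta_r})=\Gamma_{\delta_1}$, and such that $h_r\rho h_r^{-1}$ and $\rho$ induce the same automorphism of $\Gamma_{\delta_1}$. As $\Gamma_{\delta_1}$ fills $Y$, these two maps are isotopic. So the class of $h_r$ commutes with $\bar f$.

Up to a bounded error at its ends, a leaf segment of length $L$ is homotopic to a path in $\Gamma_{\delta_r}$ with at most $L/m_{\delta_r}$ edges. The map $h_r$ sends this to a path with the same number of edges in the fixed graph $\Gamma_{\delta_1}$. Hence $\kappa(h_r,\lambda)\leq D/m_{\delta_r}$, with $D$ independent of $r$. Take $\bar g=h_r$ for large $r$.

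\smallskip
It remains to make the commutation hold in $\Mod(S)$. Represent $\bar g$ by a map that is the identity on $\partial Y$, and extend it by the identity to $g_0\in\Mod(S)$. Let $A$ be the group generated by twists about the components of $\partial Y$. It is free abelian on the distinct isotopy classes of these curves, and it commutes with every class supported in $Y$. Let $\theta$ be conjugation by $f$. It permutes the basis of $A$, and $\theta(g_0)=g_0t$ for some $t\in A$.

In both cases, $f^N$ is the product of a class supported outside $Y$, a power of $g_0$, and an element of $A$. Therefore $\theta^N(g_0)=g_0$, which says that $t\,\theta(t)\cdots\theta^{N-1}(t)=1$. So the exponents of $t$ sum to zero over each orbit of basis elements, and hence $t=u\,\theta(u)^{-1}$ for some $u\in A$. Then $g=g_0u$ satisfies $\theta(g)=g_0t\,\theta(u)=g$. It also represents $\bar g$, so $\kappa(g,\lambda)<\epsilon$.
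\end{proof}

\begin{lemma}\label{Lem:Irrational}
There is a constant $\epsilon_0>0$, depending only on $X$ and $\Delta$, with the following property. Let $\sigma^n$ be systems converging to $\Lambda$. Let $\lambda_1,\dots,\lambda_s$, with $s\geq1$, be distinct irrational interior minimal sublaminations of $\Lambda$. Suppose $g_i$ is supported in $Y(\lambda_i)$ and $\kappa(g_i,\lambda_i)<\epsilon_0$. Then $|g_1\cdots g_s(\sigma^n)|<|\sigma^n|$ for all large $n$.
\end{lemma}

\begin{proof}
Since $K$ is compact, there is a constant $A\geq1$ such that a geodesic segment of length $T$ in $K$, transverse to $\Delta$, meets $\Delta$ at least $T/A-1$ times and at most $A(T+1)$ times. Set $\epsilon_0=1/(6A^2)$.

Fix $i$, and write $\lambda$, $g$, $Y$ for $\lambda_i$, $g_i$, $Y(\lambda_i)$. For large $n$, the set $\sigma^n\cap Y$ is nonempty. Its components are essential in $Y$, since the collars removed in (L4) are convex. The length of its shortest component tends to infinity. Otherwise $\Lambda$ would contain an essential arc or a closed geodesic in $Y$, and this would cross $\lambda$.

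By (L2), the part of $\Lambda\cap Y$ outside $\lambda$ consists of finitely many lines and rays, with each end asymptotic to a leaf of $\lambda$. So, after increasing $C$, the inequality $\|g(\ell)\|\leq\epsilon_0|\ell|+C$ holds for all leaf segments $\ell$ of $\Lambda\cap Y$. Choose $L>C/\epsilon_0$. Then $\|g(\ell)\|<2\epsilon_0L$ for all such segments of length $L$. By compactness, the same is true for all segments of $\sigma^n\cap Y$ of length $L$, once $n$ is large.

Let $\ell$ be a component of $\sigma^n\cap Y$, of length $T$. If it is closed, cut it at a point. Dividing it into pieces of length $L$ gives $\|g(\ell)\|\leq2\epsilon_0T+C'$, with $C'$ independent of $\ell$ and $n$. The geodesic homotopic to $g(\ell)$ lies in the convex subsurface of (L4), hence in $K$. After a small perturbation, it meets $\Delta$ at most $T/(3A)+C''$ times, for another constant $C''$. On the other hand, $\ell$ meets $\Delta$ at least $T/A-1$ times, which is larger when $n$ is large.

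Replace each component $\ell$ of $\sigma^n\cap Y(\lambda_i)$ by the geodesic homotopic to $g_i(\ell)$, for all $i$ at once. The result is homotopic to $g_1\cdots g_s(\sigma^n)$, and meets $\Delta$ fewer than $|\sigma^n|$ times.
\end{proof}

\subsection{Constructing the move}

\begin{proof}[Proof of Proposition~\ref{Prop:SomeR}]
Suppose $(*_R)$ fails for every $R$, and let $(\sigma_j^R)_{j\in\ZZ}$ be an $R$-admissible sequence for which it fails. We will find a single sequence $(Z_j)$ that is a move on $(\sigma^R_j)$, and reduces its total weight, for infinitely many $R$. This is a contradiction once $R$ exceeds the word lengths of $Z_0,\dots,Z_{k-1}$.

\smallskip
\textbf{Step 1: The limit.} Pass to a subsequence so that $\sigma_j^R$ converges to a lamination $\Lambda_j$ for $0\leq j<k$. By (L1) the same then holds for all $j$, and $\Lambda_{j+k}=\phi(\Lambda_j)$. Passing to a further subsequence, we may assume that each closed leaf of $\Lambda_j$ is a component of $\sigma_j^R$ either for every $R$ or for none.

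The laminations $\Lambda_j$ and $\Lambda_{j+1}$ have no transverse intersection. Indeed, for $0\leq j<k$, such an intersection would give a pair of crossing normal paths. These would be contained in $\sigma_j^R$ and $\sigma_{j+1}^R$ for all large $R$, contrary to admissibility. The other values of $j$ follow by applying powers of $\phi$.

Let $\cM_j$ be the set of interior minimal sublaminations of $\Lambda_j$ that are not components of the systems $\sigma_j^R$. It is finite, and $\cM_{j+k}=\phi(\cM_j)$. Distinct members of $\cM_j\cup\cM_{j+1}$ are disjoint. We also have the following.
\begin{itemize}
\item[$(\dagger)$] Suppose $\mu\in\cM_j$ and $\mu\notin\cM_{j'}$, where $j'=j\pm1$. Then for large $R$, every mapping class supported in $Y(\mu)$ fixes $\sigma_{j'}^R$.
\end{itemize}
To see this, note that $\mu$ is minimal and does not cross $\Lambda_{j'}$. So either it is disjoint from $\Lambda_{j'}$, or it is contained in $\Lambda_{j'}$. In the first case it is disjoint from $\sigma_{j'}^R$ for large $R$. In the second it is a component of $\sigma_{j'}^R$, since $\mu\notin\cM_{j'}$. Either way, $\sigma_{j'}^R$ does not cross $\mu$.

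\smallskip
\textbf{Step 2: Some $\cM_j$ is nonempty.} By admissibility, we may assume that for a fixed $j_0$, each $\sigma^R_{j_0}$ has a component $\gamma^R$ of weight greater than $R$. The lengths of the $\gamma^R$ tend to infinity. Take a limit of tangent vectors at their midpoints, or at any points if they are closed. This gives a leaf of $\Lambda_{j_0}$ that never reaches $\partial X$. Since leaves meeting $\partial X$ do so transversely, the closure of this leaf misses $\partial X$. It therefore contains an interior minimal lamination $\lambda$. If $\lambda$ is closed, then $\gamma^R$ crosses it for infinitely many $R$ by (L3), so $\lambda$ is not a component of $\sigma_{j_0}^R$. Thus $\lambda\in\cM_{j_0}$.

\smallskip
\textbf{Step 3: The translates of $\lambda$.} Let $I$ be the maximal interval of integers containing $j_0$ such that $\lambda\in\cM_j$ for all $j\in I$. Then $I+ik$ is a maximal interval on which $\phi^i(\lambda)\in\cM_j$. We define finite sets $A_j\subset\ZZ$, and an element $f$ fixing $\lambda$, as follows.

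If $I$ is finite, let $A_j=\{i: j\in I+ik\}$ and $f=1$. The laminations $\phi^i(\lambda)$, for $i\in A_j\cup A_{j+1}$, are distinct. For if two of them were equal, the corresponding maximal intervals would overlap or be adjacent. They would then be equal, which is impossible for distinct translates of a finite interval.

If $I$ is infinite, then $\phi^i(\lambda)\in\cM_{j_0}$ for infinitely many $i$. Since $\cM_{j_0}$ is finite, there is a least $m\geq1$ with $\phi^m(\lambda)=\lambda$. The set of $j$ with $\lambda\in\cM_j$ is then invariant under translation by $mk$, so $I=\ZZ$. Let $A_j=\{0,\dots,m-1\}$ for all $j$, and $f=\phi^m$.

In both cases $\phi^i(\lambda)\in\cM_j$ for $i\in A_j$, and at least one of $A_0,\dots,A_{k-1}$ is nonempty.

\smallskip
\textbf{Step 4: The move.} We choose $g$ supported in $Y(\lambda)$ and commuting with $f$, and write $g_i=\phi^ig\phi^{-i}$.

Suppose $\lambda$ is closed. For each $j\in I$, Lemma~\ref{Lem:Closed} gives the handedness $e$ with which $\Lambda_j$ spirals onto $\lambda$. It is the same for all $j\in I$, because $\Lambda_j$ and $\Lambda_{j+1}$ do not cross. Since $\phi$ preserves orientation, $\Lambda_j$ spirals onto $\phi^i(\lambda)$ with the same handedness whenever $i\in A_j$. Let $g=T_\lambda^{-e}$.

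Suppose $\lambda$ is irrational. By Lemma~\ref{Lem:Contract} and \eqref{Eq:Conjugate}, we may choose $g$ so that $\kappa(g_i,\phi^i(\lambda))<\epsilon_0$ for the finitely many $i$ in $A_0\cup\dots\cup A_{k-1}$.

Now set
\[ G_j=\prod_{i\in A_j}g_i, \qquad Z_j=\prod_{i\in A_j\cup A_{j+1}}g_i. \]
The factors in each product commute, since they are supported near distinct members of $\cM_j\cup\cM_{j+1}$. We have $Z_{j+k}=\phi Z_j\phi^{-1}$. When $I$ is finite, this holds because $A_{j+k}=A_j+1$. When $I=\ZZ$, it holds because $g_m=g_0$.

If $i\in A_{j+1}-A_j$, then $\phi^i(\lambda)\notin\cM_j$ by maximality of $I+ik$. So by $(\dagger)$, $g_i$ fixes $\sigma_j^R$ for large $R$. Similarly, if $i\in A_j-A_{j+1}$, then $g_i$ fixes $\sigma_{j+1}^R$. By periodicity, one lower bound on $R$ serves for all $j$. Hence for large $R$,
\[ Z_j(\sigma_j^R)=G_j(\sigma_j^R), \qquad Z_j(\sigma_{j+1}^R)=G_{j+1}(\sigma_{j+1}^R)=Z_{j+1}(\sigma_{j+1}^R). \]
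Thus $(Z_j)$ is a move on $(\sigma_j^R)$, with result $(G_j(\sigma_j^R))$.

Finally, let $0\leq j<k$. If $A_j$ is empty, then $G_j$ is the identity. Otherwise $|G_j(\sigma_j^R)|<|\sigma_j^R|$ for large $R$, by Lemma~\ref{Lem:Closed} or Lemma~\ref{Lem:Irrational}. The second alternative occurs at least once, so the move reduces the total weight.
\end{proof}

\section{Applications}\label{Sec:Applications}

We now express each property in Theorem~\ref{Thm:Main} by a chain, and check that moves preserve it. We use standard algorithms for arcs and curves on surfaces, such as computing images under mapping classes and removing bigons; see~\cite{FarbMargalit}.

\subsection{Stabilizations}

Call an arc $a$ a \emph{positive Hopf arc} if there is a simple closed curve $c$, meeting $a$ transversely once, such that $\phi(a)$ is isotopic to $T_c(a)$ rel endpoints. Define a \emph{negative Hopf arc} using $T_c^{-1}$. The following criterion is well known; compare~\cite{EtnyreLi}.

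\begin{lemma}\label{Lem:HopfArc}
An open book is a positive, respectively negative, stabilization if and only if it has a positive, respectively negative, Hopf arc.
\end{lemma}

\begin{proof}
In Definition~\ref{Def:Stab}, the cocore of the handle is a Hopf arc. Conversely, let $a$ be a Hopf arc. Then $T_c^{\mp1}\phi$ fixes $a$, so it is supported in the surface $S'$ obtained by cutting along $a$. This surface is connected because $c$ meets $a$ once.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}(1)]
Let $a$ be a Hopf arc, which we may assume misses $V$. The arcs $a$ and $T_c^{\pm1}(a)$ become disjoint after their endpoints are pushed slightly apart. So $(\phi^j(a))$ is a chain of period one. Apply any move $(Z_j)$, and let $a'=Z_0(a)$. As systems,
\[ \phi(a')=Z_0(\phi(a))=Z_0T_c^{\pm1}(a)=T_{Z_0(c)}^{\pm1}(a'). \]
By Remark~\ref{Rem:Endpoints}, $a'$ is a Hopf arc of the same sign.

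Compute $R$ by Theorem~\ref{Thm:Chains}, with $k=1$. If there is a Hopf arc of a given sign, then there is one of weight at most $R$. List the finitely many arcs $a$ of weight at most $R$. For each, the curve $c$ must be freely homotopic to the loop formed by $a$ and $\phi(a)$. So there is a single candidate for $c$, and we check whether it satisfies the definition. If it does, then Lemma~\ref{Lem:HopfArc} gives the decomposition.
\end{proof}

\subsection{Murasugi sums}

An \emph{arc basis} is a collection of disjoint arcs cutting $S$ into a single disk. It has $b_1(S)$ arcs.

\begin{lemma}\label{Lem:SumCriterion}
The open book $(S,\phi)$ is a nontrivial Murasugi sum if and only if some arc basis is the disjoint union of nonempty sets $\alpha$ and $\beta$ such that $\phi(\alpha)$ can be isotoped off $\beta$ rel endpoints.
\end{lemma}

\begin{proof}
Suppose $(S,\phi)$ is a nontrivial sum, as in Definition~\ref{Def:Sum}. Each $S_i$ is built from the disk $P$ by attaching collars and at least one 1-handle. Let $\alpha\subset S_1-P$ and $\beta\subset S_2-P$ be the cocores of these handles. Cutting $S$ along $\alpha\cup\beta$ leaves two disks glued along $P$, so $\alpha\cup\beta$ is an arc basis. Since $\alpha$ misses $S_2$, we have $\phi(\alpha)=\phi_1(\alpha)\subset S_1$. This misses $\beta$.

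Conversely, suppose $\phi(\alpha)$ is isotopic rel endpoints to $\alpha'$, disjoint from $\beta$. The collections $\alpha\cup\beta$ and $\alpha'\cup\beta$ have the same endpoints, joined in the same pairs. So cutting along $\alpha'\cup\beta$ also gives a surface with one boundary component and Euler characteristic one, that is, a disk. Identifying the two disks gives a homeomorphism $\phi_1$ of $S$ that is the identity on $\partial S$ and near $\beta$, and takes $\alpha$ to $\alpha'$. Then $\phi_2=\phi_1^{-1}\phi$ fixes $\alpha$ up to isotopy rel endpoints, so we may take it to be the identity near $\alpha$.

View $S$ as a disk $D$ with one band for each arc of the basis. Then $\phi_1$ is supported in the union of $D$ and the $\alpha$-bands, and $\phi_2$ in the union of $D$ and the $\beta$-bands. The feet of the bands form runs along $\partial D$, alternately of type $\alpha$ and type $\beta$. Choose a point between each two consecutive runs, and let $P\subset D$ be the polygon with these vertices. Each component of $D-P$ carries one run. Let $S_1$ be the union of $P$, the $\alpha$-bands, and the components carrying their feet, and define $S_2$ likewise. The union of $D$ and the $\alpha$-bands differs from $S_1$ by disks attached along boundary arcs. So after an isotopy $\phi_1$ is supported in $S_1$, and similarly $\phi_2$ is supported in $S_2$. This is a nontrivial Murasugi sum.
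\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}(2)]
Let $\alpha$ and $\beta$ be as in Lemma~\ref{Lem:SumCriterion}, chosen to miss $V$. They determine a chain of period two, with $\sigma_0=\alpha$, $\sigma_1=\beta$ and $\sigma_2=\phi(\alpha)$. Apply any move $(Z_j)$, and put $\alpha'=Z_0(\alpha)$ and $\beta'=Z_0(\beta)$. Their union is an arc basis. By the definition of a move, as systems,
\[ \beta'=Z_1(\beta), \qquad \phi(\alpha')=Z_2(\phi(\alpha))=Z_1(\phi(\alpha)). \]
All these maps fix $\partial S$, so by Remark~\ref{Rem:Endpoints} both equalities hold up to isotopy rel endpoints. Hence $\phi(\alpha')$ can be isotoped off $\beta'$ rel endpoints. That is, $\alpha'$ and $\beta'$ again satisfy the criterion.

Compute $R$ by Theorem~\ref{Thm:Chains}, with $k=2$. If the criterion holds for some arc basis, then it holds for one whose arcs all have weight at most $R$. There are finitely many such bases, including the choice of order of the endpoints along $\partial S-V$, and each has finitely many partitions. We test each by removing bigons between $\phi(\alpha)$ and $\beta$. If one passes, then the proof of Lemma~\ref{Lem:SumCriterion} constructs the summands.
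\end{proof}

\subsection{Fibered links}

A surface in $S^3$ is a Murasugi sum of two surfaces if they lie on opposite sides of a 2-sphere, meeting along a polygon in that sphere as in Definition~\ref{Def:Sum}(1). The embedded and abstract notions are related as follows~\cite{Stallings, Gabai1, Gabai2}; see also~\cite{Etnyre}.

\begin{theorem}[Stallings, Gabai]\label{Thm:Gabai}
The Murasugi sum of open books of $M_1$ and $M_2$ is an open book of $M_1\# M_2$, whose page is an embedded Murasugi sum of the two pages. Conversely, if a fiber surface in $S^3$ is an embedded Murasugi sum, then both summands are fiber surfaces, and its open book is the Murasugi sum of theirs. \qed
\end{theorem}

\begin{corollary}\label{Cor:Links}
There is an algorithm that takes a diagram of an oriented fibered link $L\subset S^3$, and decides whether its fiber is a Murasugi sum of two surfaces other than disks. It also decides whether the fiber is obtained by plumbing a Hopf band of a given sign onto another surface. Moreover, it expresses the fiber as an iterated Murasugi sum of fiber surfaces that admit no further nontrivial decomposition.
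\end{corollary}

\begin{proof}
First find the open book of $L$. To do so, enumerate all open books and triangulate the corresponding pairs of 3-manifold and binding. In parallel, search for an orientation-preserving simplicial isomorphism from a subdivision of one of these to a subdivision of $(S^3,L)$. The search stops because $L$ is fibered, and the open book it finds is that of $L$ because the fibration is unique. If the page is a disk, there is nothing more to do.

Otherwise apply Theorem~\ref{Thm:Main}. If $M_1\#M_2=S^3$, then both summands are $S^3$, so Theorem~\ref{Thm:Gabai} translates the answers into statements about embedded surfaces. For the last assertion, repeat with each summand. The process ends because the first Betti number of the page drops at each step.
\end{proof}

\subsection{Translation distance}

Suppose $S$ has genus $g$ and $b$ boundary components, with $3g+b\geq5$. The \emph{curve graph} of $S$ has a vertex for each essential nonperipheral curve, and an edge for each disjoint pair. Shackleton showed that distances in this graph, and stable translation lengths, are computable~\cite{Shackleton}. Chains give the minimal displacement as well.

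\begin{corollary}\label{Cor:Distance}
The number $\min_\gamma d(\gamma,\phi(\gamma))$, taken over all vertices $\gamma$ of the curve graph, is computable from $(S,\phi)$.
\end{corollary}

\begin{proof}
For $k\geq1$, the minimum is at most $k$ if and only if there is a chain of period $k$ whose terms are vertices of the curve graph. It is zero if and only if there is such a chain of period one with $\sigma_1=\sigma_0$. Moves preserve both conditions, so by Theorem~\ref{Thm:Chains} each can be checked on a finite list. Try $k=1,2,\dots$ in turn.
\end{proof}

\begin{remark}\label{Rem:Limits}
A move preserves the topological type of a decomposition of the page, but it may change the monodromies of the summands. So the algorithm need not find every open book to which $(S,\phi)$ destabilizes. If it repeatedly removes Hopf bands and stops before reaching a disk, a different sequence of choices might still succeed. Thus Theorem~\ref{Thm:Main} does not decide whether a fiber surface is a plumbing of Hopf bands. We do not know whether that problem is decidable.
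\end{remark}

\end{document}
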